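\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Do Carmo's problem up to $\R^{11}$]{Do Carmo's problem for CMC hypersurfaces up to $\R^{11}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete noncompact constant mean curvature hypersurface of finite index immersed in $\R^{n+1}$ is minimal whenever $n\leq 10$. This answers do Carmo's question in $\R^8$, $\R^9$, $\R^{10}$ and $\R^{11}$, where the stable Bernstein theorem is false. The proof also covers the known lower dimensions, round spheres of the same dimensions, and hyperbolic spaces of the same dimensions when the mean curvature is large.
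\end{abstract}

\maketitle

\section{Introduction}

An entire minimal graph in $\R^{n+1}$ is a hyperplane if $n\leq7$, and need not be one if $n\geq 8$; the last steps are due to J. Simons \cite{Sim68} and to E. Bombieri, E. De Giorgi and E. Giusti \cite{BDG69}. For constant mean curvature (CMC) graphs there is no critical dimension: by a theorem of S. S. Chern \cite{Che65}, an entire CMC graph always has zero mean curvature.

Both statements have counterparts for stable hypersurfaces. The \emph{stable Bernstein theorem} says that a complete two-sided stable minimal hypersurface in $\R^{n+1}$ is flat if $n\leq 6$. The case $n=2$ is classical. The cases $n=3,4,5,6$ are due, in this order, to O. Chodosh and C. Li \cite{CL24}, to Chodosh, Li, P. Minter and D. Stryker \cite{CLMS24}, to L. Mazet \cite{Maz24}, and to H. Hong, H. Li and G. Wang \cite{HLW26}. For $n\geq7$ the statement is false.

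To describe the counterpart of Chern's theorem, let $M^n$, $n\geq2$, be a two-sided CMC hypersurface immersed in the space form of curvature $K$. All hypersurfaces are smooth, connected and without boundary. We write $A$ for the second fundamental form and $H=\tr A$ for the mean curvature. An open set $U\subset M$ is \emph{stable} if
\begin{equation}\label{stability}
\int_M(|A|^2+nK)f^2\leq\int_M|\nabla f|^2
\end{equation}
for every Lipschitz function $f$ with compact support in $U$. The hypersurface is \emph{weakly stable} if \eqref{stability} holds for all $f\in C_c^\infty(M)$ of mean zero. Its \emph{index} is the supremum of the dimensions of the subspaces of $C_c^\infty(M)$ whose nonzero elements all violate \eqref{stability}. A weakly stable hypersurface thus has index at most one.

M. do Carmo \cite{dC89} asked whether a complete noncompact CMC hypersurface in $\R^{n+1}$ that is stable, or more generally has finite index, has to be minimal. For surfaces this follows from the work of A. da Silveira \cite{Sil87} and of F. L\'opez and A. Ros \cite{LR89}. The cases $n=3,4$ were settled by X. Cheng \cite{Che06} and by M. Elbert, B. Nelli and H. Rosenberg \cite{ENR07}. J. Chen, H. Hong and H. Li \cite{CHL25} treated $n=5$ with $\mu$-bubbles; see also I. Miranda \cite{Mir26}. Recently Z. Wang \cite{Wan26} reached $n=6$ by a Green function method. For $n\geq7$, positive answers have required further hypotheses, such as subexponential volume growth \cite{AdC93,INS16,NP26} or, in the work of G. Niu \cite{Niu26}, proper embeddedness.

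Our main result settles four more dimensions, with no hypothesis on embeddedness, properness, curvature or volume growth.

\begin{theorem}\label{main}
Let $2\leq n\leq10$. Every complete noncompact CMC hypersurface of finite index immersed in $\R^{n+1}$ is minimal.
\end{theorem}

We do not resolve the question for $n\geq 11$, and we do not claim that $10$ is a critical dimension. The proof applies to the other space forms as well.

\begin{theorem}\label{spaceforms}
There is a constant $H_0$ with the following property. Let $2\leq n\leq10$, and let $M^n$ be a complete two-sided CMC hypersurface of finite index, immersed either in the unit sphere $\mathbb S^{n+1}$, or in the hyperbolic space $\mathbb H^{n+1}$ of curvature $-1$ with $|H|\geq H_0$. Then $M$ is compact.
\end{theorem}

For $n\leq6$ this is proved in \cite{Wan26}, with explicit values of $H_0$; earlier cases are in \cite{CMR24,Mir26}. Some condition on $H$ is needed in $\mathbb H^{n+1}$, as horospheres and the tubes of \cite{Wan26} show.

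Our starting point is the Green function method of Hong--Li--Wang \cite{HLW26}, which follows earlier work in \cite{CL24,CCMMR26} and was carried over to CMC hypersurfaces in \cite{Wan26}. From \cite{HLW26} we take the idea of combining stability, Bochner's formula for a shifted Hessian, the divergence identity for $A^2$, and Simons' identity. The weight we use, and the plan of contradicting the constancy of the flux, are those of \cite{Wan26}. Two obstacles have to be overcome to pass $n=6$.

The first is that both \cite{CHL25} and \cite{Wan26} bound $|A|$ by blowing up and applying the stable Bernstein theorem. In \cite{Wan26} this bound yields the decay of the Green function and a gradient estimate for it. We use none of these facts. Instead we show that \emph{every} positive harmonic function $G$ on a stable open subset of a CMC hypersurface in $\R^{n+1}$, $n\leq10$, satisfies
\begin{equation}\label{introkey}
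\int G\,\big(|A|^4+|\nabla\log G|^4\big)\zeta^4\leq C\int G\,|\nabla\zeta|^4
\end{equation}
for all cutoff functions $\zeta$. Since neither $A$ nor $\nabla G$ appears on the right, the cutoff can be removed using only a spectral gap.

The second obstacle is algebraic. When $H\neq0$, Simons' identity contains a cubic term with no sign, which gets worse as $n$ grows. We offset it by multiplying the identity by a nonpolynomial function of the curvature and choosing a matching test function in \eqref{stability}. Everything then reduces to two inequalities in one variable, which are checked by hand.

Combined with the classification of closed weakly stable hypersurfaces in space forms \cite{BdC84,BdCE88}, the theorems give the following.

\begin{corollary}\label{cor}
Let $2\leq n\leq10$. A complete weakly stable CMC hypersurface in $\R^{n+1}$ with $H\ne0$ is a round sphere. A complete two-sided weakly stable CMC hypersurface in $\mathbb S^{n+1}$ is a geodesic sphere. There is no complete two-sided stable minimal hypersurface in $\mathbb S^{n+1}$.
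\end{corollary}

Indeed, all these hypersurfaces have finite index and are therefore closed. By \cite{BdC84,BdCE88}, a closed two-sided weakly stable CMC hypersurface in a simply connected space form is a geodesic sphere. For the last assertion take $f=1$ in \eqref{stability}.

\medskip
Section \ref{s2} constructs a harmonic function on the stable part of $M$. Section \ref{s3} establishes \eqref{introkey} and its version in space forms. The theorems are deduced in Section \ref{s4}, and the two elementary inequalities are proved in the Appendix.

\section{Finite index gives a harmonic function with nonzero flux}\label{s2}

This section holds in every dimension. We use two standard facts. First, a hypersurface of finite index is stable outside a compact set \cite{FC85}; otherwise infinitely many functions with disjoint supports would violate \eqref{stability}. Second, a complete noncompact CMC hypersurface in a simply connected space form has infinite volume (see \cite[Appendix]{Fre96}, or \cite[Section 3]{Wan26}).

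Fix $p\in M$. For $\rho>0$, let $\eta_\rho:M\to[0,1]$ be a Lipschitz function that equals $1$ on the intrinsic ball $B_\rho(p)$, vanishes outside $B_{2\rho}(p)$, and satisfies $|\nabla\eta_\rho|\leq1/\rho$. It has compact support when $M$ is complete. The next proposition is of a familiar kind for manifolds with positive spectrum; compare \cite{LW01}.

\begin{proposition}\label{harmonic}
Let $M^n$ be a complete noncompact two-sided CMC hypersurface of finite index in the simply connected space form of curvature $K$, and assume that $\gamma:=H^2/n+nK>0$. Then there are a smooth bounded domain $\Omega\subset M$ such that $U=M\setminus\overline\Omega$ is stable, and a harmonic function $G:U\to(0,1]$, smooth up to $\partial\Omega$, such that
\begin{enumerate}
\item $\int_UG^\beta<\infty$ for every $\beta>1$;
\item $\int_U|\nabla G|=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\Omega\neq\emptyset$ so that $U$ is stable, and an increasing exhaustion of $M$ by smooth bounded domains $\Omega_j\supset\overline\Omega$. Let $G_j$ be harmonic in $\Omega_j\setminus\overline\Omega$, equal to $1$ on $\partial\Omega$ and to $0$ on $\partial\Omega_j$, and extend it by zero outside $\Omega_j$. By the maximum principle and elliptic estimates, $G_j$ increases to a harmonic function $G:U\to(0,1]$ that is smooth up to $\partial\Omega$ and equals $1$ there. By the Dirichlet principle, the numbers
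\[
e_j=\int_U|\nabla G_j|^2=\int_{\partial\Omega}|\nabla G_j|
\]
do not increase with $j$.

For $0<\delta<1$ put $u=(G_j+\delta)^{\beta/2}-\delta^{\beta/2}$. Integration by parts gives
\begin{align*}
\int_U|\nabla u|^2
&=\frac{\beta^2}{4(\beta-1)}\int_U\big\langle\nabla G_j,\nabla\big((G_j+\delta)^{\beta-1}-\delta^{\beta-1}\big)\big\rangle\\
&\leq\frac{2^{\beta-1}\beta^2}{4(\beta-1)}\,e_1 .
\end{align*}
Let $\chi:M\to[0,1]$ be smooth, zero near $\overline\Omega$, and equal to $1$ outside a compact set. Since $|A|^2+nK\geq\gamma$, stability gives
\[
\gamma\int_U\chi^2u^2\leq2\int_U|\nabla u|^2+2^{\beta+1}\int_U|\nabla\chi|^2 .
\]
The right side is bounded independently of $\delta$ and $j$. Letting $\delta\to0$ and then $j\to\infty$ proves (i).

As $U$ has infinite volume, (i) shows that $G\not\equiv1$. By the Hopf lemma, the flux $e=\int_{\partial\Omega}|\nabla G|$ is positive. For all large $\rho$,
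\[
e=\int_U\langle\nabla G,\nabla\eta_\rho\rangle\leq\frac1\rho\int_U|\nabla G|,
\]
and (ii) follows.
\end{proof}

\section{Divergence identities and a weighted integral estimate}\label{s3}

In this section $2\leq n\leq10$, and $M^n$ is a two-sided CMC hypersurface in a space form of curvature $K$, oriented so that $H\geq0$. Completeness is not needed. We fix a positive harmonic function $G$ on an open set $U\subset M$. The letter $C$ denotes absolute constants.

Put
\[
X=-\nabla\log G,\qquad w=|X|,\qquad S=\nabla X=-\nabla^2\log G .
\]
For a vector field $Y$ let $\dv_GY=G^{-1}\dv(GY)=\dv Y-\langle X,Y\rangle$. Since $G$ is harmonic,
\begin{equation}\label{transport}
\tr S=w^2,\qquad\dv_G(fX)=\langle X,\nabla f\rangle
\end{equation}
for every locally Lipschitz function $f$.

To treat all dimensions at once, we extend $X$, $S$, $A$ and $\nabla A$ by zero to the rank ten bundle $TM\oplus\R^{10-n}$, and write $I$ for the identity of this bundle. Define
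\[
h=\frac H{10},\qquad B=A-hI,\qquad t=\frac{|B|}{\sqrt{90}},\qquad R=8hB-B^2+9t^2I .
\]
Then $B$ and $R$ are trace-free, and
\begin{equation}\label{decomp}
|A|^2=90t^2+10h^2,\qquad HA-A^2=R+9(h^2-t^2)I .
\end{equation}
The functions $w$ and $t$ are locally Lipschitz. Formulas containing their gradients are meant almost everywhere, and these gradients vanish almost everywhere on $\{w=0\}$ and $\{t=0\}$ respectively.

We need three standard algebraic facts. The third is the refined Kato inequality of \cite{SSY75}.

\begin{lemma}\label{algebra}
Let $E$ be a trace-free symmetric $10\times10$ matrix.
\begin{enumerate}
\item $|Ev|^2\leq\frac9{10}|E|^2|v|^2$ for all $v\in\R^{10}$.
\item $\big|E^2-\frac1{10}|E|^2I\big|^2\leq\frac{64}{90}|E|^4$.
\item If $T$ is a totally symmetric trace-free $3$-tensor on $\R^{10}$, then
\[
\sum_k\Big(\sum_{i,j}E_{ij}T_{ijk}\Big)^2\leq\frac56|E|^2|T|^2.
\]
\end{enumerate}
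\end{lemma}

\begin{proof}
(i) Each eigenvalue $\lambda$ is minus the sum of the other nine, so $\lambda^2\leq9(|E|^2-\lambda^2)$.

(ii) The claim is that $\tr E^4\leq\frac{73}{90}|E|^4$. It holds because the Weyl part of the curvature tensor $E_{ik}E_{jl}-E_{il}E_{jk}$ has squared norm $\frac{73}{36}|E|^4-\frac52\tr E^4$; see \cite[Section 3.1]{HLW26}.

(iii) Diagonalize $E$, and put $x=\sum_kT_{kkk}^2$ and $y=\sum_{i\neq k}T_{iik}^2$. The left side is at most $|E|^2(x+y)$. Since $T$ is trace-free, $x\leq9y$. Hence $|T|^2\geq x+3y\geq\frac65(x+y)$.
\end{proof}

By (ii), $|B^2-9t^2I|\leq8t|B|$. Since $\tr B^3=\langle B,B^2-9t^2I\rangle$, we get
\begin{equation}\label{Rbound}
|R|^2\leq5760\,t^2(t+h)^2,\qquad|\tr B^3|\leq720\,t^3 .
\end{equation}
By the Codazzi equation and the constancy of $H$, the tensor $\nabla B=\nabla A$ is totally symmetric and trace-free. So (iii) gives
\begin{equation}\label{kato}
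\tfrac1{90}|\nabla A|^2\geq\tfrac65|\nabla t|^2 .
\end{equation}

We shall compute modulo divergences of controlled size. Set
\[
m=w+t+h+\sqrt{|K|},\qquad D=|S|+|\nabla A|+m^2 .
\]
Write $a\simeq b$ if $a=b+\dv_GY$ for a locally Lipschitz vector field $Y$ on $U$ with $|Y|\leq CmD$. Write $a\preceq b$ if $a\leq b+\dv_GY$ for such a $Y$.

\begin{proposition}\label{bochner}
We have $|S|^2\preceq Cm^4$ and
\begin{equation}\label{B}
\frac{16}{45}|\nabla w|^2+\frac{143}{1440}w^4+9(h^2-t^2)w^2+(n-1)Kw^2\preceq1356\,t^2(t+h)^2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{transport} and Bochner's formula,
\[
\dv_G\big(\tfrac12w^2X\big)=S(X,X),\qquad\dv_G(SX)=|S|^2+S(X,X)+\Ric(X,X).
\]
The Codazzi equation gives $\dv(HA-A^2)=-\frac12\nabla|A|^2$. With \eqref{transport} and \eqref{decomp} this yields
\begin{align*}
\dv_G\big((HA-A^2)X+\tfrac12|A|^2X\big)&=\langle HA-A^2,\,S-X\otimes X\rangle\\
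&=\langle R,S\rangle-R(X,X),
\end{align*}
because $S-X\otimes X$ is trace-free. Therefore
\begin{equation}\label{three}
S(X,X)\simeq0,\qquad|S|^2+\Ric(X,X)\simeq0,\qquad\langle R,S\rangle\simeq R(X,X).
\end{equation}
By the Gauss equation and \eqref{decomp},
\[
\Ric(X,X)=R(X,X)+9(h^2-t^2)w^2+(n-1)Kw^2 .
\]
In particular $|S|^2\preceq Cm^4$.

Now consider the trace-free tensors
\[
Z=S-\tfrac19(w^2I-X\otimes X),\qquad L=X\otimes X-\tfrac1{10}w^2I .
\]
They satisfy
\begin{gather*}
|S|^2=|Z|^2-\tfrac29S(X,X)+\tfrac19w^4,\qquad\langle Z,L\rangle=S(X,X),\qquad|L|^2=\tfrac9{10}w^4,\\
\langle R,Z\rangle=\langle R,S\rangle+\tfrac19R(X,X),\qquad\langle R,L\rangle=R(X,X).
\end{gather*}
Thus \eqref{three} gives $\langle Z,L\rangle\simeq0$, $\langle R,Z\rangle\simeq\frac{10}9R(X,X)$, and
\begin{equation}\label{Z1}
0\simeq|Z|^2+\tfrac19w^4+R(X,X)+9(h^2-t^2)w^2+(n-1)Kw^2 .
\end{equation}
Since $2\cdot\frac{17}{25}\cdot\frac{10}{17}\cdot\big(\frac{10}9+\frac5{36}\big)=1$, expanding a square gives
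\begin{equation}\label{Z2}
0\leq\frac{17}{25}\Big|Z+\frac{10}{17}R+\frac5{36}L\Big|^2
\simeq\frac{17}{25}|Z|^2+R(X,X)+\frac4{17}|R|^2+\frac{17}{1440}w^4 .
\end{equation}
Subtracting \eqref{Z2} from \eqref{Z1} eliminates $R(X,X)$:
\[
\frac8{25}|Z|^2+\frac{143}{1440}w^4+9(h^2-t^2)w^2+(n-1)Kw^2\preceq\frac4{17}|R|^2 .
\]
Finally $w\nabla w=SX=ZX$, so $|Z|^2\geq\frac{10}9|\nabla w|^2$ by Lemma \ref{algebra}(i). Now \eqref{B} follows from \eqref{Rbound} and $\frac4{17}\cdot5760<1356$.
\end{proof}

We turn to Simons' identity. The test function and the multiplier are
\begin{equation}\label{phipsi}
\varphi(t)=\sqrt{92t^2+66th+50h^2},\qquad\psi(t)=\frac{230}3-55\Big(\frac h{t+h}\Big)^{6/5},
\end{equation}
with $\psi\equiv\frac{230}3$ if $h=0$. Note that $0<\psi\leq\frac{230}3$. The two properties we need are stated in the next lemma, which is proved in the Appendix. Primes denote derivatives in $t$.

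\begin{lemma}\label{elementary}
\leavevmode
\begin{enumerate}
\item For $t>0$ and $h\geq0$ we have $(\varphi')^2\leq\frac65\psi+t\psi'\leq92$.
\item There is $c_0>0$ such that, for all $w,t,h\geq0$, the quantity
\begin{align*}
F={}&\frac{143}{1440}w^4+9(h^2-t^2)w^2-1356\,t^2(t+h)^2\\
&-10\psi\,t^2(9t-h)(t+h)+\Big(90t^2+10h^2-\frac{w^2}4\Big)\Big(\frac{16}{45}w^2+\varphi^2\Big)
\end{align*}
satisfies $F\geq c_0(w+t+h)^4$.
\end{enumerate}
\end{lemma}

From now on $\varphi$, $\psi$ and $F$ are regarded as functions on $U$.

\begin{proposition}\label{simons}
We have $|\nabla A|^2\preceq Cm^4$ and
\begin{equation}\label{S}
|\nabla\varphi|^2+\frac{K\psi}{90}\big(n|A|^2-H^2\big)\preceq10\psi\,t^2(9t-h)(t+h).
\end{equation}
\end{proposition}

\begin{proof}
Simons' identity for a CMC hypersurface in a space form reads
\[
\tfrac12\Delta|A|^2=|\nabla A|^2+H\tr A^3-|A|^4+K\big(n|A|^2-H^2\big).
\]
By \eqref{transport}, $\Delta|A|^2=\dv_G(\nabla|A|^2+|A|^2X)\simeq0$, which proves the first claim. Substituting $A=B+hI$ and using \eqref{Rbound}, we find
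\[
H\tr A^3-|A|^4=10h\tr B^3+10h^2|B|^2-|B|^4\geq-900\,t^2(9t-h)(t+h).
\]
Together with \eqref{decomp} and \eqref{kato}, this gives
\begin{equation}\label{Dt}
\tfrac12\Delta t^2\geq\tfrac65|\nabla t|^2-10t^2(9t-h)(t+h)+\tfrac K{90}\big(n|A|^2-H^2\big).
\end{equation}
Let $\Phi(t)=\int_0^ts\,\psi(s)\,ds$ and $Y=\frac12\psi\nabla t^2+\Phi(t)X$. Since $t^2$ is smooth, $Y$ is locally Lipschitz, and $|Y|\leq CmD$. By \eqref{transport} and \eqref{Dt},
\begin{align*}
\dv_GY&=\tfrac12\psi\,\Delta t^2+t\psi'|\nabla t|^2\\
&\geq\big(\tfrac65\psi+t\psi'\big)|\nabla t|^2-10\psi\,t^2(9t-h)(t+h)+\tfrac{K\psi}{90}\big(n|A|^2-H^2\big).
\end{align*}
By Lemma \ref{elementary}(i), the first term in the last line is at least $|\nabla\varphi|^2$.
\end{proof}

Stability has not been used so far. It enters in the main estimate, which contains \eqref{introkey} as the case $K=0$.

\begin{theorem}\label{key}
There are absolute constants $\varepsilon_0\in(0,10^{-3}]$ and $C_0$ with the following property. If $U$ is stable and $K\geq-\varepsilon_0H^2$, then
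\begin{equation}\label{keyineq}
\int_UG\,m^4\zeta^4\leq C_0\int_UG\,|\nabla\zeta|^4
\end{equation}
for every Lipschitz function $\zeta\geq0$ with compact support in $U$.
\end{theorem}

\begin{proof}
All cutoff errors will be bounded by multiples of
\[
\mathcal E=\int_UG\big(mD\,\zeta^3|\nabla\zeta|+m^2\zeta^2|\nabla\zeta|^2\big).
\]
Integration by parts shows that
\begin{equation}\label{ibp}
a\preceq b\quad\Longrightarrow\quad\int_UG\,a\,\zeta^4\leq\int_UG\,b\,\zeta^4+C\mathcal E .
\end{equation}

Let $u$ be Lipschitz with compact support in $U$, and take $f=G^{1/2}u$ in \eqref{stability}. The mixed term $\frac12\int\langle\nabla G,\nabla u^2\rangle$ vanishes because $G$ is harmonic. Hence
\[
\int_UG\Big(|A|^2+nK-\frac{w^2}4\Big)u^2\leq\int_UG|\nabla u|^2 .
\]
Apply this to $u=w\zeta^2$, $u=\varphi\zeta^2$ and $u=\zeta^2$, and add the results with the weights $\frac{16}{45}$, $1$ and $K_+=\max\{K,0\}$. Since $w+\varphi\leq Cm$ and $|\nabla w|+|\nabla\varphi|\leq CD$, we obtain
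\begin{multline*}
\int_UG\Big(|A|^2+nK-\frac{w^2}4\Big)\Big(\frac{16}{45}w^2+\varphi^2+K_+\Big)\zeta^4\\
\leq\int_UG\Big(\frac{16}{45}|\nabla w|^2+|\nabla\varphi|^2\Big)\zeta^4+C\mathcal E .
\end{multline*}
We estimate the right side by \eqref{B}, \eqref{S} and \eqref{ibp}. The result is
\begin{equation}\label{sum}
\int_UG\,(F+F_K)\,\zeta^4\leq C\mathcal E,
\end{equation}
where $F$ is as in Lemma \ref{elementary} and
\begin{align*}
F_K={}&K\Big[(n-1)w^2+n\Big(\frac{16}{45}w^2+\varphi^2\Big)+\frac\psi{90}\big(n|A|^2-H^2\big)\Big]\\
&+K_+\Big(|A|^2+nK-\frac{w^2}4\Big).
\end{align*}

The square bracket lies between $w^2$ and $C(w+t+h)^2$. If $K\geq0$, it follows that $F_K\geq nK^2$. If $-\varepsilon_0H^2\leq K<0$, then $|K|\leq100\varepsilon_0h^2\leq h^2$ and $F_K\geq-C\varepsilon_0(w+t+h)^4$. Fix $\varepsilon_0$ so small that $C\varepsilon_0\leq c_0/2$. In both cases Lemma \ref{elementary}(ii) gives $m^4\leq C(F+F_K)$, so \eqref{sum} implies $\int_UGm^4\zeta^4\leq C\mathcal E$.

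Propositions \ref{bochner} and \ref{simons} also give $D^2\preceq Cm^4$. By \eqref{ibp},
\[
\mathcal I:=\int_UG\,D^2\zeta^4\leq C\mathcal E .
\]
Put $\mathcal J=\int_UG|\nabla\zeta|^4$. Since $m^2\leq D$, H\"older's inequality gives
\[
\mathcal E\leq\mathcal I^{3/4}\mathcal J^{1/4}+\mathcal I^{1/2}\mathcal J^{1/2}.
\]
The integral $\mathcal I$ is finite because $\zeta$ has compact support, so Young's inequality yields $\mathcal I\leq C\mathcal J$. As $m^4\leq D^2$, this proves \eqref{keyineq}.
\end{proof}

\section{Proof of the main theorems}\label{s4}

\begin{proof}[Proof of Theorems \ref{main} and \ref{spaceforms}]
Let $H_0=\varepsilon_0^{-1/2}$. A counterexample to either theorem would be a complete noncompact two-sided CMC hypersurface $M^n$ of finite index, with
\[
n\leq10,\qquad K\geq-\varepsilon_0H^2,\qquad(H,K)\neq(0,0).
\]
Here we use that two-sidedness is automatic when $H\neq0$. Orient $M$ so that $H\geq0$. Since $\varepsilon_0\leq10^{-3}$, we have $H^2/n+nK>0$. Let $U$ and $G$ be given by Proposition \ref{harmonic}, and let $\chi$ be the cutoff function in its proof.

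For $\varepsilon>0$ we apply Theorem \ref{key} to $\zeta=G^\varepsilon\chi\eta_\rho$. Since $|\nabla G^\varepsilon|=\varepsilon wG^\varepsilon$ and $w\leq m$,
\[
|\nabla\zeta|^4\leq27\,G^{4\varepsilon}\big(\varepsilon^4m^4\chi^4\eta_\rho^4+|\nabla\chi|^4+\rho^{-4}\big).
\]
If $27C_0\varepsilon^4\leq\frac12$, the first term can be absorbed into the left side of \eqref{keyineq}. Using $G\leq1$, we get
\[
\int_UG^{1+4\varepsilon}m^4\chi^4\eta_\rho^4\leq54\,C_0\Big(\int_U|\nabla\chi|^4+\rho^{-4}\int_UG^{1+4\varepsilon}\Big).
\]
The last integral is finite by Proposition \ref{harmonic}(i). Let first $\rho\to\infty$ and then $\varepsilon\to0$. Fatou's lemma gives
\[
\int_UG\,m^4\chi^4\leq54\,C_0\int_U|\nabla\chi|^4<\infty .
\]
Now $m\geq m_0:=h+\sqrt{|K|}>0$, so $|\nabla G|=Gw\leq m_0^{-3}Gm^4$. Moreover $\chi=1$ outside a compact set, and $G$ is smooth up to $\partial U$. Hence $\int_U|\nabla G|<\infty$, which contradicts Proposition \ref{harmonic}(ii).
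\end{proof}

We end with a comment on higher dimensions. The restriction $n\leq10$ is needed only for Theorem \ref{key}. The argument above therefore answers do Carmo's question in any dimension in which \eqref{introkey} holds. Our proof of \eqref{introkey} has little room to spare: for $h=0$, the coefficient of $t^4$ in $F$ is $8280-6900-1356=24$. We have not extended it to $n=11$.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{elementary}]
(i) Put $x=h/(t+h)\in[0,1]$ and $p(x)=92-118x+76x^2$, so that $\varphi^2=(t+h)^2p(x)$. Since $92\cdot50-33^2=3511$, differentiation gives
\[
(\varphi')^2=\frac{(92t+33h)^2}{\varphi^2}=92-\frac{3511x^2}{p(x)},\qquad\frac65\psi+t\psi'=92-66x^{11/5}.
\]
As $66\cdot53<3511$, it suffices to show that $x^{1/5}p(x)\leq53$ on $[0,1]$.

The derivative of $x^{1/5}p(x)$ has the sign of $23-177x+209x^2$. This quadratic is positive at $0.16$ and negative at $1/6$, so its smaller root $x_1$ lies between these two numbers. The maximum of $x^{1/5}p(x)$ on $[0,1]$ is attained at $x_1$ or at $1$, and $p(1)=50$. Since $0.7^5>1/6$ and $p$ decreases on $[0,1/6]$,
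\[
x_1^{1/5}p(x_1)<0.7\cdot p(0.16)<0.7\cdot75.1<53 .
\]

(ii) The function $F$ is continuous on $[0,\infty)^3$ and homogeneous of degree four. It is therefore enough to show that $F>0$ away from the origin. Collecting powers of $w$ gives
\begin{equation}\label{Fsplit}
F=\frac1{96}w^4+\Big(\frac1{18}h^2-\frac{33}2th\Big)w^2+r,
\end{equation}
where
\[
r=(90t^2+10h^2)\varphi^2-10\psi\,t^2(9t-h)(t+h)-1356\,t^2(t+h)^2 .
\]
If $h=0$, then $F=\frac1{96}w^4+24t^4$ and we are done. Otherwise we may assume that $h=1$. By \eqref{phipsi},
\[
r=24t^4-\frac{8716}3t^3+\frac{14492}3t^2+660t+500+550\,t^2(9t-1)(t+1)^{-1/5}.
\]
Completing the square shows that $\frac1{96}w^4-\frac{33}2tw^2\geq-6534\,t^2$. Hence \eqref{Fsplit} gives
\begin{equation}\label{Fg}
F\geq t^2g(t)+660t+500,
\end{equation}
where
\[
g(t)=24t^2-2906t-1704+550(9t-1)(t+1)^{-1/5}.
\]
With $v=t+1$ we have
\begin{align*}
g'(t)&=48v+3960v^{-1/5}+1100v^{-6/5}-2954,\\
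g''(t)&=48-792v^{-6/5}-1320v^{-11/5}.
\end{align*}
Also $g(0)=-2254$, and $g(2)=9350\cdot3^{-1/5}-7420>60$ because $3^{-1/5}>4/5$.

\smallskip
\textbf{Case 1:} $t\geq2$. By the arithmetic--geometric mean inequality and $(5/8)^6<2/33$,
\[
48v+5\cdot792v^{-1/5}\geq6\,(48\cdot792^5)^{1/6}=4752\,(2/33)^{1/6}>2970 .
\]
So $g'>0$. Thus $g(t)\geq g(2)>0$, and $F>0$ by \eqref{Fg}.

\smallskip
\textbf{Case 2:} $0\leq t\leq2$. At $t=0$, \eqref{Fg} gives $F\geq500$, so assume $t>0$. On $[0,2]$ we have $g''\leq48-792/9<0$. Hence $g$ lies above its chord, and $g(t)\geq-2254+1157t$. The arithmetic--geometric mean inequality gives
\begin{align*}
425t+\frac{660}t&\geq2\sqrt{280500}>1058,\\
360t+360t+\frac{500}{t^2}&\geq3\,(500\cdot360^2)^{1/3}>1200 .
\end{align*}
Since $425+720<1157$, it follows from \eqref{Fg} that
\[
\frac F{t^2}\geq g(t)+\frac{660}t+\frac{500}{t^2}>-2254+1058+1200>0 .\qedhere
\]
\end{proof}

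\end{document}
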